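# Finitary operators and division rings for one-relator groups and graphs of groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a locally indicable fundamental group of a graph of Hughes-free embeddable groups is Hughes-free embeddable, with no condition on the edge groups. Consequently, torsion-free one-relator groups have Hughes-free division rings in every characteristic, and the group algebra of every one-relator group over every field is coherent. We also prove Dubrovin's conjecture for every left order on a class of groups that includes free groups and left-orderable 3-manifold groups. The latter argument comes from viewing generalized power series as the linearization of a finiteness space.

## 1. Introduction

Throughout, $E$ is a division ring and $E*G=\bigoplus_{g\in G}E\bar g$ is a crossed product. Thus the $\bar g$ are units, $\bar 1=1$, $\bar gE=E\bar g$, and $\bar g\bar h\in E^\times\overline{gh}$. Group algebras are the basic example.

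Suppose that $E*G$ is contained in a division ring $D$ and generates it. For $H\le G$, let $D_H$ be the division subring generated by $E*H$. We call $D$ a *Linnell division ring* if the following holds for every $H\le G$:

> If the cosets $Ht_1,\dots,Ht_n$ are distinct, then $\bar t_1,\dots,\bar t_n$ are left linearly independent over $D_H$.

A group is *locally indicable* if each nontrivial finitely generated subgroup maps onto $\mathbb Z$. For such a group, $D$ is *Hughes-free* if the powers of $\bar t$ are left linearly independent over $D_N$ whenever $H\le G$ is finitely generated and $H/N=\langle tN\rangle\cong\mathbb Z$. In particular, a Linnell division ring for a locally indicable group is Hughes-free. Hughes-free division rings are unique when they exist [Hu].

A locally indicable group is *Hughes-free embeddable* if all its crossed products, over all division rings, have Hughes-free division rings. Conjecturally every locally indicable group has this property [J, Conjecture 1].

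### Previous results

For group algebras over fields of characteristic zero, Hughes-free division rings exist by Jaikin-Zapirain and López-Álvarez [JLÁ]. Using this, Jaikin-Zapirain and Linton [JL] proved that $K[G]$ is *coherent* when $G$ is a one-relator group and $\operatorname{char}K=0$. Coherence means that finitely generated one-sided ideals are finitely presented. They also covered one-relator groups with torsion over any field. The torsion-free case in positive characteristic was left open, because the Hughes-free division ring was not known to exist.

Lewin and Lewin [LL] embedded the group algebra of any torsion-free one-relator group in a division ring. Fisher and Sánchez-Peralta [FS] proved that this embedding is Hughes-free, and the algebra coherent, when the group is virtually compact special. According to a recent preprint [O], this hypothesis holds for all hyperbolic one-relator groups.

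For graphs of Hughes-free embeddable groups, [FS] gives embeddings in division rings but does not show that they are Hughes-free. Fisher, Gardam and Sánchez-Peralta [FGS] recently proved Hughes-free combination theorems under additional hypotheses on the edge groups, such as being retracts of the vertex groups or injecting into their abelianizations.

For a left-ordered group $G$, the ring $E*G$ acts on the space $V$ of series with well-ordered support. Dubrovin [D1] proved that its nonzero elements act invertibly. *Dubrovin's conjecture* says that the division closure of $E*G$ in $\operatorname{End}(V)$ is a division ring (see [JL, §2.3]). Here the division closure is the smallest subring that contains $E*G$ and is closed under inverting units of $\operatorname{End}(V)$.

The conjecture is known for bi-invariant orders (Malcev–Neumann), for Ore domains, and for certain special ordered groups, notably the universal cover of $\mathrm{SL}_2(\mathbb R)$ [D2, GS]. Gräter [G] proved it for Conradian orders whenever the Hughes-free division ring exists. To my knowledge, it was open for arbitrary left orders even on the free group of rank two.

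### New results

**Theorem A.** *Every torsion-free one-relator group is Hughes-free embeddable. For every one-relator group $G$ and every field $K$, the algebra $K[G]$ is coherent.*

**Theorem B.** *Let $G$ be the fundamental group of a graph of groups whose vertex groups are Hughes-free embeddable. Then every crossed product $E*G$ has a Linnell division ring. In particular, $G$ is Hughes-free embeddable if it is locally indicable.*

**Theorem C.** *Let $G$ be any group. If every crossed product of $G$ over a division ring embeds in a division ring, then every such crossed product has a Linnell division ring.*

Let $\mathcal A$ be the smallest class of groups that contains the trivial group and is closed under free products, directed unions, and extensions with amenable quotient. It contains all free-by-amenable groups and Linnell's class $\mathcal C$. Hence it contains all 3-manifold groups [KL, Theorem 1.4].

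**Theorem D.** *Dubrovin's conjecture holds for every left order on a group $G\in\mathcal A$ and every crossed product $E*G$. The resulting division ring is Linnell.*

The two conjectures for all locally indicable groups and all left-ordered groups are not settled here.

### Method

Blute, Cockett, Jacqmin and Scott [BCJS, §4.1] showed that the supports of generalized power series form a finiteness space in Ehrhard's sense. Under the relation "having finite intersection", the artinian and narrow subsets of a poset are dual to its noetherian subsets. We use two features of the operators that respect this duality.

First, they act on two dual spaces of series. An operator that is monotone on both spaces is invertible (Lemma 2.1). A count in a Bass–Serre tree supplies both monotonicity statements and gives Theorem D.

Second, they include all diagonal matrices, and diagonal matrices separate cosets. In Section 4, commuting indeterminates play a similar role. They generate a field, so they can be absorbed into the coefficients of a crossed product. That argument needs no order, and gives Theorems C, B and A.

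## 2. Finitary operators

In Sections 2 and 3, fix a nontrivial left-ordered group $G$ and a crossed product $E*G$. Thus $x<y$ implies $gx<gy$, and $G$ has no greatest or least element.

Let $V$ be the right $E$-space of functions $f:G\to E$ with well-ordered support, viewed as columns. Let $V'$ be the left $E$-space of functions $\xi:G\to E$ whose support contains no infinite strictly increasing sequence, viewed as rows. These are the two dual classes of supports in [BCJS]. A set belonging to both is finite, so
$$\xi f=\sum_x\xi(x)f(x)$$
defines a nondegenerate pairing. Put
$$v(f)=\min\operatorname{supp}f,\qquad w(\xi)=\max\operatorname{supp}\xi,$$
with $v(0)=+\infty$ and $w(0)=-\infty$. Write $\delta_x\in V$ and $\varepsilon_x\in V'$ for the standard unit vectors.

Call $T\in\operatorname{End}(V_E)$ *finitary* if for each $\xi\in V'$ there is a row $\xi T\in V'$ such that $(\xi T)f=\xi(Tf)$ for all $f$. The finitary operators form a ring $\mathcal E$, acting on $V$ on the left and on $V'$ on the right. With $T_{yx}=\varepsilon_yT\delta_x$, we have
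$$(Tf)(y)=\sum_xT_{yx}f(x),\qquad(\xi T)(x)=\sum_y\xi(y)T_{yx}.\tag{1}$$

Every diagonal matrix is finitary, as is the permutation matrix of an order automorphism. Identify $f\in V$ with $\sum_x\bar xf(x)$. Left multiplication then embeds $E*G$ in $\mathcal E$. An element $e\in E$ acts diagonally, with entry $\bar x^{-1}e\bar x$ at $x$.

Call $T\in\mathcal E$ *regular* if it has no zero row or column and both maps
$$p_T(x)=v(T\delta_x),\qquad q_T(y)=w(\varepsilon_yT)$$
are strictly increasing. For example, $e\bar g$ is regular for $e\ne0$, with $p_{e\bar g}(x)=gx$.

**Lemma 2.1.** *If $T$ is regular, then $p_T$ and $q_T$ are mutually inverse, and*
$$v(Tf)=p_T(v(f)),\qquad w(\xi T)=q_T(w(\xi))\tag{2}$$
*for nonzero $f$ and $\xi$. The regular operators form a subgroup of $\mathcal E^\times$.*

*Proof.* Write $p=p_T$ and $q=q_T$. Since $T_{p(x),x}\ne0$, we have $qp(x)\ge x$. Similarly, $pq(y)\le y$. Hence $p(qp(x))\le p(x)$, and strict monotonicity gives $qp(x)=x$. Likewise $pq(y)=y$.

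Let $v(f)=x$. In the first sum of (1), every term vanishes if $y<p(x)$, and exactly one term is nonzero if $y=p(x)$. This proves the first formula in (2), and the second is symmetric. In particular, $T$ is injective on $V$ and on $V'$.

Surjectivity follows by transfinite elimination, as in [D1]. Given $h\in V$, we construct a strictly increasing sequence $x_\beta$ and scalars $a_\beta$. Setting
$$f_\alpha=\sum_{\beta<\alpha}\delta_{x_\beta}a_\beta,\qquad r_\alpha=h-Tf_\alpha,$$
we require $v(r_\alpha)>p(x_\beta)$ for all $\beta<\alpha$.

If $r_\alpha\ne0$, take $x_\alpha=q(v(r_\alpha))$, which exceeds all earlier $x_\beta$, and choose $a_\alpha$ to cancel the leading coefficient of $r_\alpha$. At a limit ordinal $\alpha$, the requirement follows from (2) and
$$r_\alpha=r_{\beta+1}-T(f_\alpha-f_{\beta+1}).$$
The $x_\beta$ are distinct, so the process stops, and then $Tf_\alpha=h$. Symmetrically, $T$ is surjective on $V'$.

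If $\xi=\eta T$, then $\xi(T^{-1}f)=\eta f$. Thus $T^{-1}\in\mathcal E$. Finally, (2) shows that products and inverses of regular operators are regular. ∎

**Lemma 2.2.** *Let $T_1,\dots,T_n$ be regular, with $n\ge1$. If $p_{T_1}(x),\dots,p_{T_n}(x)$ are distinct for every $x$, then $T=\sum_iT_i$ is regular.*

*Proof.* By Lemma 2.1, the $q_{T_i}(y)$ are also distinct for every $y$. Therefore no leading terms cancel, and $p_T=\min_ip_{T_i}$ and $q_T=\max_iq_{T_i}$. Both maps are strictly increasing. ∎

For $H\le G$, put
$$\mathcal E_H=\{T\in\mathcal E: T_{yx}=0\text{ unless }y\in Hx\}.$$
This is the centralizer of the diagonal projections onto the cosets $Hx$. It is therefore a subring closed under inverting units of $\mathcal E$, and it contains $E*H$.

Call $H$ *good* if $E*H$ lies in a division subring of $\mathcal E$ whose nonzero elements are all regular. In that case the division closure $D_H$ of $E*H$ in $\mathcal E$ is such a division subring, and $D_H\subseteq\mathcal E_H$. Consequently,
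$$p_d(x),\ q_d(x)\in Hx\qquad(0\ne d\in D_H,\ x\in G).\tag{3}$$
Lemma 2.2 now gives the following.

**Lemma 2.3.** *Let $H$ be good. If $d_1,\dots,d_n\in D_H$ are nonzero and the cosets $Ht_1,\dots,Ht_n$ are distinct, then $\sum_i d_i\bar t_i$ is regular.* ∎

## 3. Proof of Theorem D

### Free products

**Proposition 3.1.** *If good subgroups $H_1,H_2\le G$ generate their free product $H$, then $H$ is good.*

Write $D_i=D_{H_i}$. For a finite-dimensional left $E$-subspace $W$ of any left $\mathcal E$-module, define
$$\chi(W)=\dim_{D_1}(D_1W)+\dim_{D_2}(D_2W)-\dim_EW.$$
Our use of submodularity and of orders on trees is in the spirit of the proofs of the Hanna Neumann conjecture by Friedman [F] and Mineyev [M].

Since $D_i(W\cap W')\subseteq D_iW\cap D_iW'$, we have
$$\chi(W+W')+\chi(W\cap W')\le\chi(W)+\chi(W').\tag{4}$$
If $\theta$ is a homomorphism of left $\mathcal E$-modules, then $D_i(W\cap\ker\theta)\subseteq D_iW\cap\ker\theta$. Rank–nullity gives
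$$\chi(\theta W)+\chi(W\cap\ker\theta)\le\chi(W).\tag{5}$$

Order $Y=G\times\{1,2\}$ lexicographically, comparing the $G$-coordinates first. Regard $F\in V^2$ as a function on $Y$. If $F\ne0$, let $\ell(F)$ be the least element of its support, called its *leading position*. By (2), if $T$ is regular and $\ell(F)=(x,j)$, then $\ell(TF)=(p_T(x),j)$.

**Lemma 3.2.** *Let $W\subseteq V^2$ be a nonzero finite-dimensional left $E$-subspace. Then $\chi(W)\ge1$. If $\chi(W)=1$, the leading positions of all nonzero elements of $W$ have the same second coordinate.*

*Proof.* Let $\Lambda=\ell(W\setminus\{0\})$, and choose one vector of $W$ for each position in $\Lambda$. These vectors are $E$-independent, so $\Lambda$ is finite. They also span $W$: subtracting a left $E$-multiple of a chosen vector cancels any given leading term, and this process terminates because $\Lambda$ is finite. Hence $|\Lambda|=\dim_EW$.

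By (3), multiplication by a nonzero element of $D_i$ keeps a leading position in its $H_i$-orbit. Vectors with leading positions in distinct $H_i$-orbits are therefore $D_i$-independent. Thus $\Lambda$ meets at most $\dim_{D_i}(D_iW)$ orbits of $H_i$.

Consider the graph with edge set $Y$ and vertex set $(H_1\backslash Y)\sqcup(H_2\backslash Y)$, where $y$ joins $H_1y$ to $H_2y$. Since $H=H_1*H_2$ acts freely on $Y$, this graph is a disjoint union of Bass–Serre trees. The second coordinate is constant on each tree.

The edges in $\Lambda$, with their endpoints, form a nonempty finite forest $\Gamma$. The two counts above give
$$\chi(W)\ge\#\text{vertices}(\Gamma)-\#\text{edges}(\Gamma)=\#\text{components}(\Gamma).$$
Both assertions follow. ∎

**Lemma 3.3.** *Every nonzero finite-dimensional left $E$-subspace $W\subseteq\mathcal E$ has $\chi(W)\ge1$. If two such subspaces have $\chi=1$ and nonzero intersection, their sum has $\chi=1$.*

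*Proof.* Choose $x$ with $W\delta_x\ne0$, and put $\theta(S)=(S\delta_x,0)$. Lemma 3.2 gives $\chi(\theta W)\ge1$. Induction on dimension gives $\chi(W\cap\ker\theta)\ge0$. The first assertion follows from (5), and the second then follows from (4). ∎

Call $T\in\mathcal E$ *left-linked* if $1$ and $T$ lie in a finite-dimensional left $E$-subspace $W\subseteq\mathcal E$ with $\chi(W)=1$. Define *right-linked* in the same way, using right $E$-subspaces and the right dimensions of $WD_1$, $WD_2$ and $W$.

Lemmas 3.2 and 3.3 also hold for right subspaces. One replaces $V$ by $V'$, least positions by greatest positions, and $p_T$ by $q_T$. By (3), the same forest serves in the proof.

**Lemma 3.4.** *A nonzero operator that is both left-linked and right-linked is regular.*

*Proof.* Let $1,T\in W$, where $W$ is a left subspace with $\chi(W)=1$. Given $x<x'$, put
$$\theta(S)=(S\delta_{x'},S\delta_x).$$
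Since $\theta(1)\ne0$, inequality (5) and Lemmas 3.2 and 3.3 force $W\cap\ker\theta=0$ and $\chi(\theta W)=1$.

Now $\ell(\theta(1))=(x,2)$. By Lemma 3.2, the nonzero vector $\theta(T)$ also has its leading position in $G\times\{2\}$. This says that
$$T\delta_x\ne0\qquad\text{and}\qquad v(T\delta_x)<v(T\delta_{x'}).$$
As $G$ has no greatest element, $T$ has no zero column and $p_T$ is strictly increasing.

For $y'<y$, apply the right-hand argument to $S\mapsto(\varepsilon_yS,\varepsilon_{y'}S)$. The image of $1$ has greatest position $(y,1)$. We obtain $\varepsilon_yT\ne0$ and $w(\varepsilon_yT)>w(\varepsilon_{y'}T)$. Thus $T$ has no zero row and $q_T$ is strictly increasing. ∎

*Proof of Proposition 3.1.* Let $\mathcal D$ be the set of operators that are both left-linked and right-linked. By Lemmas 3.4 and 2.1, its nonzero elements are regular units of $\mathcal E$. We show that $\mathcal D$ is a division ring containing $D_1$ and $D_2$. In each step we check the left-hand condition; the right-hand one is symmetric.

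For $d\in D_1$, take $W=E+Ed$. Then $D_1W=D_1$ and $\dim_{D_2}(D_2W)\le\dim_EW$. So $\chi(W)\le1$, and equality holds by Lemma 3.3. The same argument applies to $D_2$.

Let $S,T\in\mathcal D$ be nonzero, with left subspaces $W_S,W_T$ witnessing that they are left-linked. Right multiplication by a unit is an automorphism of the left module $\mathcal E$, so it preserves $\chi$. Using Lemma 3.3, we obtain three subspaces with $\chi=1$:

- $W_S+W_T$, whose summands share $1$. It contains $1$ and $T\pm S$.
- $W_S+W_TS$, whose summands share $S$. It contains $1$ and $TS$.
- $W_SS^{-1}$, which contains $1$ and $S^{-1}$.

Hence $\mathcal D$ is a division ring. It contains $E*H$, which is generated by $E*H_1$ and $E*H_2$. ∎

### Amenable extensions

**Proposition 3.5.** *If $N\trianglelefteq H\le G$, with $N$ good and $Q=H/N$ amenable, then $H$ is good.*

*Proof.* For $h\in H$, conjugation by $\bar h$ preserves $E*N$, and hence $D_N$. By Lemma 2.3, the subring $S=\sum_{h\in H}D_N\bar h$ is a crossed product $D_N*Q$ whose nonzero elements are regular. In particular, $S$ is a domain.

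We apply Tamari's argument. Let $a,b\in S$ be nonzero, with supports in a finite set $\Sigma\subseteq Q$. By amenability, there is a finite set $\Phi\subseteq Q$ with $|\Phi\Sigma|<2|\Phi|$. On pairs of elements supported in $\Phi$, the left $D_N$-linear map $(u,u')\mapsto ua-u'b$ has nonzero kernel, by comparison of dimensions.

Thus $S$ is a left Ore domain. Its fractions $a^{-1}b$ form a division subring of $\mathcal E$, and the nonzero ones are regular by Lemma 2.1. ∎

*Proof of Theorem D.* We may assume $G\ne1$. The trivial subgroup is good. A directed union of good subgroups is good, as one sees by taking the union of their division rings.

Consider the class of groups all of whose isomorphic copies inside $G$ are good. By these observations and Propositions 3.1 and 3.5, it contains $\mathcal A$. Hence $G$ is good. The division ring $D_G$ is generated by $E*G$, so it is also the division closure of $E*G$ in $\operatorname{End}(V)$. It is Linnell by Lemma 2.3. ∎

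## 4. Generic diagonal operators: Theorems B and C

In Section 2, the Linnell property came from diagonal projections commuting with $E*H$. A division ring cannot contain nontrivial projections. Consider instead, after extending scalars, a diagonal operator with a different indeterminate on each coset $Hx$. It still separates the cosets, and its conjugates under $G$ commute with one another. We now adjoin such operators abstractly.

Let $G$ be any group and $R=E*G$. Let $\Omega=\bigsqcup_{H\le G}G/H$ be the disjoint union of the left coset spaces. Let $A$ be the free abelian group on symbols $z_\omega$ for $\omega\in\Omega$, written multiplicatively, with $g(z_\omega)=z_{g\omega}$.

Give $\widetilde R=\mathbb Z[A]\otimes_{\mathbb Z}R$ the associative multiplication
$$(a\otimes r)(b\otimes s)=a\,g(b)\otimes rs\qquad(r\in E\bar g).$$
Then $\widetilde R$ contains $R$. The $z_\omega$ commute with $E$ and with one another, and
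$$\bar g\,z_\omega=z_{g\omega}\,\bar g.\tag{6}$$

**Proposition 4.1.** *If $\widetilde R$ is contained in a division ring $\Delta$, then the division subring of $\Delta$ generated by $R$ is Linnell.*

*Proof.* We use the Dedekind–Artin argument for independence of eigenvectors. Fix $H\le G$, and let $z$ be the variable indexed by the trivial coset in $G/H$. By (6), $z$ commutes with $E*H$. Its centralizer in $\Delta$ is a division subring, so $z$ commutes with $D_H$.

Suppose that $\sum_{i=1}^nd_i\bar t_i=0$, where $d_i\in D_H$ and the cosets $Ht_i$ are distinct. Put $u_i=d_i\bar t_i$ and $z_i=z_{t_i^{-1}H}$. The variables $z_i$ are distinct, and (6) gives
$$zu_i=d_iz\bar t_i=u_iz_i.$$
Multiplying the relation on the left by powers of $z$ gives
$$\sum_{i=1}^nu_iz_i^k=0\qquad(0\le k<n).$$
The Vandermonde matrix $(z_i^k)$ is invertible over the commutative subfield of $\Delta$ generated by the $z_i$. Therefore every $u_i$ is zero, and so is every $d_i$. ∎

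*Proof of Theorem C.* The ring $\widetilde R$ is a crossed product $E[A]*G$. The Laurent polynomial ring $E[A]$ is a directed union of Noetherian domains, so it is an Ore domain. Let $L$ be its division ring of fractions.

Each automorphism of $E[A]$ extends uniquely to $L$. The crossed product identities persist by this uniqueness, so $\widetilde R$ embeds in a crossed product $L*G$. By hypothesis, $L*G$ embeds in a division ring. Apply Proposition 4.1. ∎

*Proof of Theorem B.* We use the following theorem of Fisher and Sánchez-Peralta [FS, Theorem 1.4(1)].

> Let $G$ be the fundamental group of a graph of groups, and let $k*G$ be a crossed product over a division ring $k$. Suppose that each vertex group $G_v$ is locally indicable and each $k*G_v$ has a Hughes-free division ring. Then $k*G$ embeds in a division ring.

Our vertex groups are Hughes-free embeddable, so this applies to every $k$ and every crossed product $k*G$. Theorem C gives the conclusion. ∎

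We record two further consequences.

**Corollary 4.2.** *If $G$ is the torsion-free fundamental group of a compact 3-manifold, then every crossed product $E*G$ has a Linnell division ring.*

*Proof.* All these crossed products embed in division rings by [FS, Theorem 1.3(2)]. Apply Theorem C. ∎

**Corollary 4.3.** *Fix a field $K$. If $K[G]$ embeds in a division ring for every locally indicable group $G$, then all these algebras have Linnell division rings. The same holds with "left-orderable" in place of "locally indicable".*

*Proof.* For $R=K[G]$ we have $\widetilde R=K[A\rtimes G]$. Both classes contain the free abelian groups and are closed under extensions. Apply Proposition 4.1. ∎

## 5. One-relator groups: Theorem A

### Hughes-free embeddability

Let $G$ be a torsion-free one-relator group. By Brodskii's theorem [B], $G$ is locally indicable, and hence so are its subgroups. Free groups are covered by Theorem B with trivial vertex groups, so assume the relator is nontrivial.

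Suppose first that the presentation is finite. Linton's form of the Magnus–Moldavanskii–Masters hierarchy [Li, §1.2] gives subgroups
$$G=G_0\ge G_1\ge\dots\ge G_n$$
such that each $G_i$ with $i<n$ is an HNN extension of $G_{i+1}$, and $G_n$ is finite cyclic. Since $G$ is torsion-free, $G_n$ is trivial. Applying Theorem B successively to $G_{n-1},\dots,G_0$ shows that $G$ is Hughes-free embeddable.

In general, $G$ is the free product of a finitely generated one-relator group and a free group, and Theorem B applies once more.

In particular, by [FS, Theorem 1.8], the Lewin–Lewin division ring is always Hughes-free.

### Coherence

If $G$ has torsion, $K[G]$ is already known to be coherent for every field $K$ [JL, §1.2]. Let $G$ be torsion-free, put $R=K[G]$, and let $D$ be the Hughes-free division ring just obtained. The remaining argument is due to Jaikin-Zapirain and Linton [JL]. We include it to show that it needs no assumption on the characteristic.

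**Step 1: $\operatorname{Tor}_2^R(M,D)=0$ for every right $R$-module $M$.**

If $G$ is free, then $R$ has global dimension at most one and the claim is immediate. Otherwise, Lyndon's identity theorem [Ly] gives a free resolution of right modules
$$0\longrightarrow R\longrightarrow R^{(S)}\longrightarrow R\longrightarrow K\longrightarrow0,$$
where $S$ is the generating set. Thus $R$ has global dimension at most two. The first map has the form $r\mapsto(\alpha_sr)_{s\in S}$, with some $\alpha_s\ne0$.

Give $M\otimes_KD$ the action $g(m\otimes d)=mg^{-1}\otimes gd$. Then
$$\operatorname{Tor}_2^R(M,D)\cong H_2(G;M\otimes_KD)\cong\{F\in M\otimes_KD:\alpha_sF=0\text{ for all }s\}.$$
It suffices to show that each nonzero $\alpha=\sum_ga_gg\in R$ acts injectively on $M\otimes_KD$.

A locally indicable group admits a Conradian left order. For such an order, Gräter's theorem [G, Theorem 8.1 and Corollary 8.3] says that the action of $R$ on $V$ extends to the Hughes-free division ring $D$. Hence $d\mapsto d\delta_1$ embeds $D$ in $V$ as a left $R$-module. Consequently $M\otimes_KD$ embeds in the space of functions $F:G\to M$ with well-ordered support, with action
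$$(gF)(x)=F(g^{-1}x)g^{-1}.$$

Let $F\ne0$ and $x_0=\min\operatorname{supp}F$. Choose $g_0\in\operatorname{supp}\alpha$ minimizing $g_0x_0$. Every other $g\in\operatorname{supp}\alpha$ satisfies $g^{-1}g_0x_0<x_0$. Therefore
$$(\alpha F)(g_0x_0)=a_{g_0}F(x_0)g_0^{-1}\ne0.$$

**Step 2: finitely generated right ideals are finitely presented.**

Let $I$ be such an ideal, and choose an exact sequence
$$0\longrightarrow P\longrightarrow R^m\longrightarrow I\longrightarrow0.$$
Since $R$ has global dimension at most two, $P$ is projective. By Step 1,
$$\operatorname{Tor}_1^R(I,D)=\operatorname{Tor}_2^R(R/I,D)=0.$$
So $P\otimes_RD$ embeds in $D^m$ and is finite-dimensional.

Write $P$ as a direct summand of a free module $U$. Choose finitely many elements of $P$ whose images span $P\otimes_RD$. They lie in a submodule $U_0$ generated by finitely many basis elements of $U$. The map $P\to U/U_0$ becomes zero after tensoring with $D$. Since the free module $U/U_0$ embeds in $(U/U_0)\otimes_RD$, that map is itself zero.

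Thus $P\subseteq U_0$, and the retraction $U\to P$ maps $U_0$ onto $P$. Hence $P$ is finitely generated and $R$ is right coherent. The anti-automorphism $g\mapsto g^{-1}$ gives left coherence. This completes the proof of Theorem A. ∎

## References

Where an arXiv number is given, theorem and section numbers refer to that version.

- [BCJS] R. Blute, R. Cockett, P.-A. Jacqmin, P. Scott, *Finiteness spaces and generalized power series*, arXiv preprint, May 2018.
- [B] S. D. Brodskii, *Equations over groups and groups with one defining relation*, Sibirsk. Mat. Zh. 25 (1984).
- [D1] N. I. Dubrovin, *Invertibility of the group ring of a right-ordered group over a division ring*, Mat. Zametki 42 (1987).
- [D2] N. I. Dubrovin, *Rational closures of group rings of left-ordered groups*, Mat. Sb. 184 (1993).
- [FGS] S. P. Fisher, G. Gardam, P. Sánchez-Peralta, *Stable finiteness and combination theorems for Hughes-free embeddings*, arXiv:2611.34571.
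- [FS] S. P. Fisher, P. Sánchez-Peralta, *Division rings for group algebras of virtually compact special groups and 3-manifold groups*, arXiv:2303.08165.
- [F] J. Friedman, *Sheaves on graphs, their homological invariants, and a proof of the Hanna Neumann conjecture*, Mem. Amer. Math. Soc. 233 (2015).
- [G] J. Gräter, *Free division rings of fractions of crossed products of groups with Conradian left-orders*, Forum Math. 32 (2020); arXiv:1910.07021.
- [GS] J. Gräter, R. P. Sperner, *On embedding left-ordered groups into division rings*, Forum Math. 27 (2015).
- [Hu] I. Hughes, *Division rings of fractions for group rings*, Comm. Pure Appl. Math. 23 (1970).
- [J] A. Jaikin-Zapirain, *The universality of Hughes-free division rings*, Selecta Math. 27 (2021).
- [JL] A. Jaikin-Zapirain, M. Linton, *On the coherence of one-relator groups and their group algebras*, Ann. of Math. 201 (2025); arXiv:2303.05976.
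- [JLÁ] A. Jaikin-Zapirain, D. López-Álvarez, *The strong Atiyah and Lück approximation conjectures for one-relator groups*, Math. Ann. 376 (2020).
- [KL] D. Kielak, M. Linton, *Group rings of three-manifold groups*, arXiv:2303.15907.
- [LL] J. Lewin, T. Lewin, *An embedding of the group algebra of a torsion-free one-relator group in a field*, J. Algebra 52 (1978).
- [Li] M. Linton, *One-relator hierarchies*, Duke Math. J. 174 (2025); arXiv:2202.11324.
- [Ly] R. C. Lyndon, *Cohomology theory of groups with a single defining relation*, Ann. of Math. 52 (1950).
- [M] I. Mineyev, *Submultiplicativity and the Hanna Neumann conjecture*, Ann. of Math. 175 (2012).
- [O] OpenAI, *Virtual compact specialness of hyperbolic one-relator groups*, preprint, September 2026, github.com/openai/math.
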